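\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cY}{\mathcal Y}
\newcommand{\ii}{\mathrm i}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\dive}{div}

\begin{document}

\begin{abstract}
We study the recovery of the coefficients of $\Box_g+q$ in a relatively compact domain of a globally hyperbolic manifold. For known $g$, we prove a two-sided Lipschitz estimate for $q$ from formally determined data, provided that every point is reached from outside by an achronal null geodesic. This condition replaces the null-cone foliation of Filippas and Oksanen, and it always holds if the Cauchy surfaces are noncompact. We also show that the Cauchy data determine the metric itself, up to the natural gauge, whenever one inextendible timelike curve avoids the closed domain. The proofs use first arrivals of waves to strip off layers backwards in time.
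\end{abstract}

\title[Lorentzian inverse problems without a foliation]{Stability and uniqueness in the Lorentzian Calder\'on problem without a null-cone foliation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

In the Lorentzian Calder\'on problem one knows the boundary values of the solutions of a wave equation, and one seeks its coefficients. Throughout, $(\M,g)$ is a connected globally hyperbolic manifold of dimension $1+n$ with $n\ge2$, and $M\Subset\M$ is open with smooth boundary. We write $\Omega=\M\setminus\overline M$ and $\Box_g=-\dive_g\nabla$. The Cauchy data set of $\Box_g+q$ is
\[
\mathcal C_{g,q}=\bigl\{(u|_{\partial M},\partial_\nu u|_{\partial M}):u\in C^\infty(\overline M),\ (\Box_g+q)u=0\text{ in }M\bigr\},
\]
where $\nu$ is a fixed vector field transversal to $\partial M$.

Filippas and Oksanen \cite{FO} proved Lipschitz stability for $q$, and hence uniqueness, when $\overline M$ lies in a causal diamond smoothly foliated by the future null cones of an exterior timelike curve. These cones may not have cut points or caustics anywhere in the diamond. Our stability result, Theorem~\ref{thm_main}, needs only the following.

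\begin{assumption}[Illumination]\label{ass}
The compact set $K\subset M$ satisfies $\partial J^-(x)\cap\Omega\neq\emptyset$ for every $x\in K$.
\end{assumption}

This holds for every $K$ if some inextendible timelike curve avoids $\overline M$. Such a curve exists under the hypothesis of \cite{FO}, and it exists for \emph{every} $g$ and $M$ if the Cauchy surfaces are noncompact; see Section~\ref{sec_examples}. The stability result has the following consequence, which is false without Assumption~\ref{ass}.

\begin{theorem}\label{thm_potential}
Let $K$ satisfy Assumption~\ref{ass}, and let $q_1,q_2$ be smooth and supported in $K$. If $\mathcal C_{g,q_1}\subset\mathcal C_{g,q_2}$, then $q_1=q_2$.
\end{theorem}

The method is not confined to a fixed conformal class.

\begin{theorem}\label{thm_metric}
Let $g_1,g_2$ be smooth globally hyperbolic metrics on $\M$ and let $q_1,q_2\in C^\infty(\M;\R)$. Suppose that the metrics, their time orientations and the potentials agree outside $M$, and that some inextendible timelike curve does not meet $\overline M$. If $\mathcal C_{g_1,q_1}\subset\mathcal C_{g_2,q_2}$, then there are a diffeomorphism $\Phi$ of $\M$ and a smooth function $\rho>0$, with $\Phi=\mathrm{id}$ and $\rho=1$ outside $M$, such that
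\begin{equation}\label{eq_gauge}
\Phi^*g_2=\rho^{\frac4{n-1}}g_1,\qquad \Phi^*q_2=\rho^{-\frac{n+3}{n-1}}(\Box_{g_1}+q_1)\rho .
\end{equation}
If $q_1=q_2=0$, then $\rho=1$ and $\Phi^*g_2=g_1$.
\end{theorem}

The transformations \eqref{eq_gauge} preserve the Cauchy data, so nothing more can be recovered. In particular, two globally hyperbolic, compactly supported perturbations of the Minkowski metric with the same Cauchy data are isometric, however large they are.

\subsection{The main stability result}

Fix a Cauchy temporal function $t$, and set $t_M=\max_{\overline M}t$ and $\Sigma=\{t=t_M+1\}$. Let $G_q$ be the retarded solution operator of $\Box_g+q$. We call a smooth function $f$ \emph{optical} if $L=-\nabla f$ is a nonvanishing future-directed null vector field. A \emph{beam} is a pair $(\chi,f)$, where $0\le\chi\in C_0^\infty(\Omega)$ and $f$ is optical near $\supp\chi$. As in \cite{FO}, it produces one wave for each delay $\tau\in\R$:
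\[
V_{q,\tau}=G_q\bigl(\chi\,\delta'(f-\tau)\bigr),\qquad
\widehat V_q(\omega)=\int e^{\ii\omega\tau}V_{q,\tau}\,d\tau=G_q\bigl(\ii\omega\chi e^{\ii\omega f}\bigr).
\]

Given $q_1,q_2$ supported in $K$, let $w_\tau=V_{q_1,\tau}-V_{q_2,\tau}$. In general $w_\tau$ has infinite energy, because it is singular on the wave front. In \cite{FO} this is handled by measuring behind the front. That is not enough once the front has folded, and we use a microlocal cut-off instead. A \emph{filter} is a pseudodifferential operator $\Pi$ of order zero on $\M$ whose kernel has compact support in $\{t>t_M\}^2$. For beams $(\chi_i,f^i)$ and filters $\Pi_i$, $1\le i\le N$, we set
\begin{equation}\label{eq_E}
\mathcal E^2=\sum_{i=1}^N\int\|\Pi_iw^i_\tau\|_{H^1(\Sigma)}^2\,d\tau
+\sum_{i=1}^N\int\frac{\|\widehat w^i(\omega)\|^2_{H^1(\Sigma)}+\|\partial_t\widehat w^i(\omega)\|^2_{L^2(\Sigma)}}{\langle\omega\rangle^{2n+2}}\,d\omega .
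\end{equation}
The first term is the filtered energy of the scattered waves, and the second is a weak norm of their Cauchy data on $\Sigma$. The distribution $\Box_g(1_\Omega\widehat w^i)$ is supported on $\partial M$ and depends only on the Cauchy data of $\widehat w^i$ there. Hence $\mathcal E$ is determined by the Cauchy data of the waves on $\partial M$. These data depend on $1+n$ variables, as $q$ does, so the problem is formally determined. After adding constants to the $f^i$, at most one beam is active for each $\tau$.

Given $k\in\mathbb N$ and $A>0$, we call $q\in C^\infty(\M)$ \emph{admissible} if $\supp q\subset K$ and $\|q\|_{C^k}\le A$.

\begin{theorem}\label{thm_main}
Let $K$ satisfy Assumption~\ref{ass}. There are finitely many beams and filters, and an integer $k$, with the following property. For each $A>0$ there is $C>0$ such that all admissible $q_1,q_2$ satisfy
\[
C^{-1}\mathcal E\le\|q_1-q_2\|_{L^2(K)}\le C\mathcal E .
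\]
\end{theorem}

\begin{remark}
The first inequality shows that $\mathcal E$ cannot be replaced by an essentially smaller quantity, so caustics cost no derivatives. Theorem~\ref{thm_main} differs from \cite[Theorem~1.6]{FO} in its measurements as well as in its hypothesis: it uses several narrow beams adapted to $g$, and the norm \eqref{eq_E}. We make no claim about a single prescribed family of folded cones. The constant in the second inequality comes from a compactness argument.
\end{remark}

\subsection{Examples}\label{sec_examples}

\subsubsection{Domains avoided by a timelike curve}
Let $\gamma\subset\Omega$ be an inextendible timelike curve, and let $t_-<\min_{\overline M}t$. The connected set $\gamma\cup\{t<t_-\}\subset\Omega$ meets both $J^-(x)$ and its complement, for every $x$. So Assumption~\ref{ass} holds for all $K$.

If $\M\cong\R\times\Sigma$ with $\Sigma$ noncompact, take $\gamma=\R\times\{y\}$ with $y$ outside the projection of $\overline M$. Under the null-cone foliation assumption, \cite[Lemma~2.1]{FO} gives a timelike segment in $\Omega$, from $p$ to $p'$, with $\overline M\subset I^+(p)\setminus J^+(p')$. Every inextendible timelike extension of it avoids $\overline M$. Thus, for $n\ge2$, Theorem~\ref{thm_potential} contains \cite[Theorem~1.2]{FO}.

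\subsubsection{Sharpness on the Einstein cylinder}
Let $\M=\R\times S^3$ with the product metric, and let $M=(0,\ell)\times S^3$. The set $\partial J^-(t_0,y)$ extends down to the point $(t_0-\pi,-y)$. Hence all $K\subset M$ satisfy Assumption~\ref{ass} if and only if $\ell\le\pi$. We claim that uniqueness fails for every $\ell>\pi$.

Take $\epsilon>0$ small, a real $q_0\in C_0^\infty(0,\ell)$ equal to $1$ on $[\epsilon,\pi+2\epsilon]$, and a real $0\neq\zeta\in C_0^\infty(\epsilon,2\epsilon)$. Put
\[
q_1=q_0(t)+\zeta(t),\qquad q_2=q_0(t)+\zeta(t-\pi).
\]
For $\Box_g+1$, spherical harmonics of degree $j$ oscillate with frequency $j+1$. So the evolution $R$ of this equation over time $\pi$ is minus the pullback by the antipodal map. It commutes with the evolution $E$ of $\Box_g+1+\zeta$ over $[\epsilon,2\epsilon]$. The evolutions for $q_1$ and $q_2$ over $[\epsilon,\pi+2\epsilon]$ are $RE$ and $ER$, and therefore $\mathcal C_{g,q_1}=\mathcal C_{g,q_2}$.

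A conformal diffeomorphism of $\M$ fixing an open set pointwise is the identity. So the same example shows that the timelike curve in Theorem~\ref{thm_metric} cannot be dispensed with.

\subsection{Previous literature}

Time-dependent potentials on Minkowski space were recovered by Stefanov \cite{St}. The Boundary Control method \cite{Be} treats time-independent coefficients, and it extends to analytic time dependence \cite{Es}. On a general background the data give the light ray transform of $q$ \cite{SY}, whose injectivity is known only in special geometries. Alexakis, Feizmohammadi and Oksanen \cite{AFO1,AFO2} recovered $q$ under curvature bounds. They use only the lateral boundary of a finite cylinder and allow potentials without compact support. That version of the problem is not covered here. Stability in the presence of caustics was studied for time-independent wave speeds in \cite{BZ}.

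For unknown metrics, the closest results are those of Oksanen, Rakesh and Salo. They proved uniqueness when one metric is the Minkowski metric \cite{ORS1} or is close to it \cite{ORS2}. The general theorem of \cite{ORS2} requires global eikonal solutions that form a coordinate system and satisfy a spanning condition. Theorem~\ref{thm_metric} needs none of these hypotheses, although it uses the full Cauchy data where they use formally determined data. Metrics with separable time dependence are treated in \cite{CJLT}, and counterexamples on noncompact domains are given in \cite{OS}.

Several of our tools are borrowed. Estimating the difference of two waves on their front goes back to Rakesh and Salo \cite{RS}, who adapted the method of Bukhgeim and Klibanov \cite{BK}. The integration over the delay is from Krishnan, Rakesh and Senapati \cite{KRS}. The sources, the progressive wave expansion and the gluing lemma follow \cite{FO}. The comparison of waves with different fronts and the spanning condition are from \cite{ORS2}, and wave coordinates appear in \cite{ORS1}. Earliest arrivals were used to avoid caustics by Kurylev, Lassas and Uhlmann \cite{KLU}, for nonlinear equations. We identify points through the values of solutions as in \cite{LTU,LLS}, and we use a compactness--uniqueness argument as in \cite{BLR}.

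The new observation is that the estimate on the front localizes near a \emph{latest} point at which the coefficients differ. The only global information needed there is that the waves vanish ahead of their fronts, and a single achronal null geodesic provides it.

\subsection{Plan of the paper}

Section~\ref{sec_waves} constructs progressive waves near an achronal null geodesic. Section~\ref{sec_energy} contains the local energy estimate and two local uniqueness results. Theorems~\ref{thm_main} and~\ref{thm_potential} are proved in Section~\ref{sec_stab}, and Theorem~\ref{thm_metric} in Section~\ref{sec_metric}. The latter uses no microlocal analysis. The standard facts (L1)--(L5) and (M1)--(M4) are stated in the two appendices.

\section{Progressive wave representation}\label{sec_waves}

For an optical function $f$ we write $\theta=\Box_gf$ and $\mathcal H_\tau=\{f=\tau\}$. Such an $f$ is nondecreasing along future-directed causal curves, and strictly increasing along timelike ones. For $u=u(x,\tau)$ we put $u^\sharp(x)=u(x,f(x))$. Since $df$ is null, the chain rule gives, with $P=\Box_g+q$ acting in $x$,
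\begin{equation}\label{eq_chain}
P(u^\sharp)=(Pu)^\sharp+(2L+\theta)(\partial_\tau u)^\sharp .
\end{equation}
A \emph{diamond} is a set of the form $I^+(p)\cap I^-(p')$.

\subsection{Optical functions near an achronal segment}

An \emph{achronal segment} is a future-directed null geodesic $\sigma$ from $p_0$ to $x_0\neq p_0$ with $p_0\not\ll x_0$. By (L2) and (L3), one exists for every $p_0\in\partial J^-(x_0)\setminus\{x_0\}$.

Take points $p_0<a<p<x_0$ on $\sigma$, and fix a future-directed timelike vector field near $a$. For $a'$ near $a$, let $\gamma_{a'}$ be its integral curve with $\gamma_{a'}(0)=a'$. Define
\[
\Exp_{a'}(\tau,v)=\exp_{\gamma_{a'}(\tau)}v,\qquad v\in T_{\gamma_{a'}(\tau)}\M\text{ future-directed and null}.
\]

\begin{lemma}\label{lem_optical}
There is a diamond $D\supset\sigma[p,x_0]$ with the following properties.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item For $a'$ near $a$, the map $\Exp_{a'}$ has a smooth local inverse on $D$, whose $\tau$-component $f_{a'}$ is optical and depends smoothly on $a'$. The segment $\sigma[p,x_0]$ is tangent to $\nabla f_a$.
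\item Every null geodesic arriving at $x_0$ with direction close to that of $\sigma$ is tangent to $\nabla f_{a'}$ along its part near $\sigma[p,x_0]$, for some $a'$ close to $a$. This part is an achronal segment.
\end{enumerate}
\end{lemma}

\begin{proof}
Vary $(\tau,v)$, and let $J$ be the resulting Jacobi field along $c(s)=\exp(sv)$. All geodesics of the variation are null, so $g(J,\dot c)$ is constant:
\begin{equation}\label{eq_gauss}
g(J(1),\dot c(1))=\dot\tau\,g(\dot\gamma_{a'},v),\qquad g(\dot\gamma_{a'},v)<0 .
\end{equation}
Thus $J(1)=0$ forces $\dot\tau=0$, and $\Exp_{a'}$ is a local diffeomorphism wherever $c(1)$ is not conjugate to $c(0)$. By \eqref{eq_gauss}, the $\tau$-component $f$ of a local inverse has $-\nabla f$ equal to a positive multiple of $\dot c(1)$.

For $z\in\sigma[p,x_0]$, the point $a$ is interior to the achronal segment $\sigma[p_0,z]$, so it is not conjugate to $z$, by (L3). Also $\sigma$ has no self-intersections. Hence $\Exp_a$ is a diffeomorphism near the arc corresponding to $\sigma[p,x_0]$. The same holds for $a'$ near $a$, and the images contain a fixed neighbourhood $\mathcal N$ of $\sigma[p,x_0]$.

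A causal curve from $p$ to $x_0$, preceded by $\sigma[p_0,p]$, is an unbroken null geodesic by (L3). Therefore $J^+(p)\cap J^-(x_0)=\sigma[p,x_0]$. Let $p'\ll p$ and $x'\gg x_0$ tend monotonically to $p$ and $x_0$. The compact sets $J^+(p')\cap J^-(x')$ decrease to $\sigma[p,x_0]$, so eventually $D=I^+(p')\cap I^-(x')\subset\mathcal N$. This proves (a).

A geodesic as in (b) passes through a point $a'$ close to $a$, and so it belongs to the family defining $f_{a'}$. In particular $f_{a'}=0$ on the part in question. That part is achronal, because $D$ is causally convex and $f_{a'}$ increases strictly along timelike curves.
\end{proof}

\subsection{The progressive wave expansion}

The next result is a local version of \cite[Proposition~2.3]{FO}, integrated twice in $\tau$. We write $H$ for the Heaviside function.

\begin{proposition}\label{prop_wave}
Let $f$ be optical on a diamond $D$, let $0\le\chi\in C_0^\infty(D)$, and let $q$ be smooth. There is $b\in C^\infty(D\times\R)$ such that
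\begin{equation}\label{eq_U}
U_\tau:=G_q\bigl(\chi H(f-\tau)\bigr)=b(\cdot,\tau)\,(f-\tau)_+\qquad\text{in }D .
\end{equation}
The function $\alpha=b^\sharp$ does not depend on $q$. It is positive at $x$ if the integral curve of $L$ through $x$ meets $\{\chi>0\}$ before $x$. For $k$ large, \eqref{eq_U} also holds with a function $b$ whose $C^3$ norms on compact sets are bounded uniformly over admissible $q$.
\end{proposition}

\begin{proof}
Choose a Cauchy surface of $D$ in the past of $\supp\chi$. The maximal integral curves of $L$ are inextendible causal curves in $D$, so each crosses it once. Solve
\[
(2L+\theta)\alpha_1=\chi,\qquad (2L+\theta)\alpha_{j+1}=-P\alpha_j\quad(j\ge1)
\]
with zero data on this surface. The $\alpha_j$ are smooth and supported in $J^+(\supp\chi)$, and $\alpha=\alpha_1$ has the stated positivity. By Borel's theorem there is a smooth $\tilde u(x,s)$, supported over $J^+(\supp\chi)$, with Taylor series $\sum_{j\ge1}\alpha_js^j/j!$ at $s=0$. Then $e=P\tilde u+(2L+\theta)\partial_s\tilde u-\chi$ is flat at $s=0$.

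For smooth $v$ we have $P(vH(f-\tau))=(Pv)H(f-\tau)+(2Lv+\theta v)\delta(f-\tau)$. Since $\tilde u(x,0)=0$, this and \eqref{eq_chain} give
\[
P\bigl(\tilde u(\cdot,f-\tau)H(f-\tau)\bigr)-\chi H(f-\tau)=e(\cdot,f-\tau)H(f-\tau).
\]
The right-hand side is smooth in $(x,\tau)$ and supported in $J^+(\supp\chi)\cap\{f\ge\tau\}$. So is the retarded solution in $D$ with this source, by (L5) and the monotonicity of $f$. That solution is therefore flat on $\{f=\tau\}$. Subtracting it and dividing by $f-\tau$ gives \eqref{eq_U}.

For the last claim, truncate the series at a high fixed order instead of using Borel's theorem. The finitely many $\alpha_j$ involve finitely many derivatives of $q$. The remainder vanishes for $f\le\tau$, and it is locally bounded in $C^4$ by energy estimates and Sobolev embedding.
\end{proof}

Differentiating in $\tau$, and putting $\tilde b=b-(f-\tau)\partial_\tau b$, we obtain in $D$
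\begin{equation}\label{eq_V}
G_q\bigl(\chi\delta(f-\tau)\bigr)=\tilde b\,H(f-\tau),\qquad
V_{q,\tau}=\alpha\,\delta(f-\tau)-\partial_\tau\tilde b\,H(f-\tau),\qquad\tilde b^\sharp=\alpha .
\end{equation}

\section{The energy estimate}\label{sec_energy}

\subsection{Setup}

This section is local. Let $g$ be a Lorentzian metric near $x_0$, let $\nabla t$ be past-directed and timelike, and let $f$ be optical. Choose coordinates $(t,x')$ with $x_0=(T,0)$, and put
\[
\psi=t-T-|x'|^2,\qquad X=X_\epsilon=\{\psi\ge-\epsilon^2,\ t\le T\}.
\]
For small $\epsilon$, the set $X$ is a compact lens of diameter $O(\epsilon)$ on which $\nabla\psi$ is past-directed and timelike. The set $X\cup\{t>T\}$ is a neighbourhood of $x_0$. In this section $\|\cdot\|$ is the norm of $L^2(X)$, and constants are independent of $\epsilon$. Note that $|du\wedge df|$ measures the derivatives of $u$ tangent to the leaves $\mathcal H_\tau$; in particular $|Lu|\le C|du\wedge df|$.

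\begin{lemma}\label{lem_energy}
Let $P$ differ from $\Box_g$ by lower order terms with bounded coefficients. Let $u(x,\tau)$ be smooth and vanish when $t(x)\ge T$ and $f(x)\ge\tau$. Then, for small $\epsilon$,
\[
\|u^\sharp\|^2+\|du^\sharp\wedge df\|^2\le C\epsilon\sup_{\tau\in f(X)}\int_{X\cap\{f\ge\tau\}}|Pu(\cdot,\tau)|^2\,dV .
\]
\end{lemma}

\begin{proof}
Fix $\tau$. For real $u$ let
\[
J=e^{\lambda t}\Bigl(2g(\nabla u,\nabla t)\nabla u-\bigl(g(\nabla u,\nabla u)+u^2\bigr)\nabla t\Bigr),
\]
and for complex $u$ add the vector fields of the real and imaginary parts. Suppose that, in an orthonormal frame, $-\nabla t$ and $-\nabla\varphi$ are positive multiples of $e_0$ and $e_0+se_1$, where $0\le s\le1$. Then $d\varphi(J)$ is a positive multiple of $u^2+\sum_{a=0}^n(e_au)^2+2s(e_0u)(e_1u)$. Taking $\varphi=t,\psi,f$ gives
\[
dt(J)\ge ce^{\lambda t}(|u|^2+|du|^2),\qquad d\psi(J)\ge0,\qquad df(J)\ge ce^{\lambda t}(|u|^2+|du\wedge df|^2).
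\]
The second derivatives of $u$ enter $\dive J$ only through $\Box_gu$. So, for a large fixed $\lambda$,
\[
\dive J\ge\lambda\,dt(J)-Ce^{\lambda t}\bigl(|u|^2+|du|^2+|Pu|^2\bigr)\ge-C|Pu|^2 .
\]
Let $\Theta_1,\Theta_2$ be smooth nondecreasing functions with values in $[0,1]$, supported in $(\tau,\infty)$ and $(-\epsilon^2,\infty)$ respectively. The field $\Theta_1(f)\Theta_2(\psi)J$ is supported in $X$, so its divergence has integral zero. Hence
\[
\int\Theta_1'(f)\Theta_2(\psi)\,df(J)\,dV\le C\int_{X\cap\{f\ge\tau\}}|Pu|^2\,dV .
\]
Let first $\Theta_1$ and then $\Theta_2$ tend to step functions. This bounds $\int_X(|u|^2+|du\wedge df|^2)\delta(f-\tau)\,dV$ by a multiple of the right-hand side. Finally integrate over $\tau\in f(X)$, an interval of length $O(\epsilon)$, and use $du^\sharp\wedge df=(d_xu\wedge df)^\sharp$.
\end{proof}

\subsection{Local uniqueness for a potential}

The compactness argument of Section~\ref{sec_stab} requires uniqueness in $L^2$.

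\begin{proposition}\label{prop_local_q}
Let $q$ be continuous, let $b(x,\tau)$ be $C^1$ with $b^\sharp(x_0)\neq0$, and let $r\in L^2$ vanish for $t>T$. Suppose that on a fixed neighbourhood of $x_0$ there is, for each $\tau$, a function $W_\tau\in H^1$ with
\[
(\Box_g+q)W_\tau=r\,b(\cdot,\tau)H(f-\tau),\qquad W_\tau=0\ \text{ on }\{t>T\}\cup\{f<\tau\}.
\]
Then $r=0$ near $x_0$.
\end{proposition}

\begin{proof}
Let $z(\cdot,\tau)\in H^1(X)$ solve $(\Box_g+q)z=r\,b(\cdot,\tau)$ with zero Cauchy data on $\{t=T\}$. Future-directed causal curves stay in $X\cap\{f>\tau\}$ until they reach $\{t=T\}$, so $z(\cdot,\tau)=W_\tau$ on this set. Since $W_\tau\in H^1$ vanishes for $f<\tau$, the trace of $z(\cdot,\tau)$ on $\mathcal H_\tau$ is zero.

Take $r_m\in C_0^\infty(\operatorname{int}X)$ and smooth $q_m,b_m$, converging to $r,q,b$ in $L^2(X)$, $C^0$ and $C^1$ respectively. The corresponding smooth solutions $z_m$ converge to $z$ in $H^1(X)$, uniformly in $\tau\in f(X)$. Hence $z_m^\sharp\to0$ in $L^2_{\rm loc}(\operatorname{int}X)$. By \eqref{eq_chain},
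\[
r_mb_m^\sharp=(\Box_g+q_m)z_m^\sharp-(2L+\theta)(\partial_\tau z_m)^\sharp .
\]
The first term on the right tends to zero in distributions. By Lemma~\ref{lem_energy} applied to $\partial_\tau z_m$, the second has norm at most $C\epsilon^{1/2}\|r_m\|$. Thus $\|rb^\sharp\|\le C\epsilon^{1/2}\|r\|$, and $r=0$ on $X$ for small $\epsilon$.
\end{proof}

\subsection{Local uniqueness for a metric}

\begin{proposition}\label{prop_local_g}
Let $g_1,g_2$ be Lorentzian metrics near $x_0\in\R^{1+n}$. Let $t$ satisfy $t(x_0)=T$ and $g_j^{-1}(dt,dt)=-1$, and put $P_j=-g_j^{ab}\partial_a\partial_b$. For $j=1,2$ and $1\le i\le N$, let
\[
u_j^i(x,\tau)=b_j^i(x,\tau)\,(f_j^i(x)-\tau)_+,\qquad\tau\in\R,
\]
solve $P_ju_j^i=0$. Here $b^i_j$ and $f^i_j$ are smooth, $b_j^i(x,f_j^i(x))\neq0$, $df_j^i$ is null for $g_j$, and $g_1^{-1}(df_1^i,dt)<0$. Assume that
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item $g_1=g_2$ and $u_1^i=u_2^i$ for $t>T$;
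\item every quadratic form vanishing at all the covectors $df_1^i(x_0)$ is a multiple of $g_1^{-1}(x_0)$.
\end{enumerate}
Then $g_1=g_2$ near $x_0$.
\end{proposition}

\begin{proof}
Let $h=g_1^{-1}-g_2^{-1}$. Fix $i$ and omit it for the moment. Since $f_j(x)=\sup\{\tau:u_j(x,\tau)\neq0\}$, the function $\bar f=f_1-f_2$ vanishes for $t\ge T$. Put $v_j=b_j\,(f_j-\tau)$ and $w=v_1-v_2$. These functions are smooth, and $w=0$ when $t\ge T$ and $f_1\ge\tau$.

We have $P_jv_j=0$ for $\tau\le f_j(x)$, and so $|P_2v_2|\le C(\tau-f_2)_+$. On $\{f_1\ge\tau\}$ this gives
\[
|P_1w|=|(P_1-P_2)v_2+P_2v_2|\le C(|h|+|\bar f|).
\]
Moreover $w(x,f_1(x))=b_2(x,f_1(x))\,\bar f(x)$, and the first factor does not vanish near $x_0$. Lemma~\ref{lem_energy}, for $g_1$ and $f_1$, therefore yields
\[
\|\bar f\|^2+\|d\bar f\wedge df_1\|^2\le C\epsilon\bigl(\|h\|^2+\|\bar f\|^2\bigr).
\]
For small $\epsilon$ it follows that $\|df_2\wedge df_1\|^2\le C\epsilon\|h\|^2$.

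Write $df_2=c\,df_1+\eta$, with $\eta$ Euclidean orthogonal to $df_1$. Then $|\eta|\le C|df_2\wedge df_1|$ and $c(x_0)=1$. As $df_j$ is null for $g_j$,
\[
c^2h(df_1,df_1)=-g_2^{-1}(df_2-\eta,df_2-\eta)=O(|\eta|).
\]
Hence $\|h(df_1^i,df_1^i)\|^2\le C\epsilon\|h\|^2$ for every $i$. By (ii) and $h(dt,dt)=0$, we have $|h|\le C\sum_i|h(df_1^i,df_1^i)|$ near $x_0$. Thus $\|h\|^2\le C\epsilon\|h\|^2$, and $h=0$ on $X$ for small $\epsilon$.
\end{proof}

\section{Proof of the stability results}\label{sec_stab}

In this section $\|\cdot\|$ is the norm of $L^2(\M)$, and $\cY=L^2(\R;H^1(\Sigma))$. Given a beam, a filter and admissible $q_1,q_2$, define
\[
Zh=(\Pi G_{q_1}h)|_\Sigma,\qquad(\cA r)(\tau)=Z(rV_{q_2,\tau}).
\]
For $r\in L^2(K)$ the second formula means $\widehat{\cA r}(\omega)=Z(r\widehat V_{q_2}(\omega))$. Subtracting the equations of the two waves gives
\begin{equation}\label{eq_w}
w_\tau=-G_{q_1}\bigl((q_1-q_2)V_{q_2,\tau}\bigr),\qquad (\Pi w_\tau)|_\Sigma=-\bigl(\cA(q_1-q_2)\bigr)(\tau).
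\end{equation}

\subsection{A microlocal estimate}

For each covector we choose an incident beam and a scattered ray that never meet at a caustic of the beam.

\begin{proposition}\label{prop_micro}
Let $x_0\in K$ and $\xi_0\in T^*_{x_0}\M\setminus0$. There are a beam $(\chi,f)$ as in Proposition~\ref{prop_wave}, a filter, an integer $k$, and a conic neighbourhood $\mathcal W$ of $(x_0,\xi_0)$ lying over $\{\alpha>0\}\subset D$, such that the following hold uniformly over admissible $q_1,q_2$ and $r\in L^2(K)$.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item $\|\cA r\|_\cY\le C\|r\|$.
\item Let $B$ be a pseudodifferential operator of order zero, with compactly supported kernel and microsupport in $\mathcal W$. There are $C,\delta_0>0$ with the following property. If $T\in\R$, $0<\delta<\delta_0$, and $\kappa\in C^\infty(\M;[0,1])$ is supported in $\{t>T-\delta\}$, then $\kappa Br=r'+r''$ with
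\[
\|r'\|\le C\bigl(\|\cA r\|_\cY+\delta^{1/2}\|r\|_{L^2(t>T-\delta)}+\|r\|_{L^2(t>T+\delta)}\bigr),\qquad\|r''\|_{H^1}\le C_{T,\delta,\kappa}\|r\| .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{1. The beam and the filter.}
By Assumption~\ref{ass} there is an achronal segment $\sigma$ from some $p_0\in\Omega$ to $x_0$. Since $n\ge2$, no open piece of the null cone lies in a hyperplane. By Lemma~\ref{lem_optical}(b) we may thus assume that $\xi_0(\dot\sigma)\neq0$ at $x_0$. Then exactly one covector $\eta_0\in\xi_0+\R\,g(\dot\sigma,\cdot)$ is null, and $\eta_0(\dot\sigma)\neq0$. Let $\beta$ be the null geodesic through $x_0$ with covector $\eta_0$, and continue $\sigma$ to the future.

The geodesics $\beta$ and $\sigma$ are distinct, so they meet in isolated points, with nonparallel tangents. By (L3) they do not meet strictly between $p_0$ and $x_0$. Let $x_0<x_1<\dots<x_d$ be their common points in $K$ after $p_0$. By (L4) we can choose $a$ and $p\in\Omega$ as in Lemma~\ref{lem_optical}, with $a$ conjugate to none of the $x_l$. Let $f=f_a$. The local inverses of $\Exp_a$ define optical functions $f_l$ near $x_l$, with $f_0=f$ and $df_l(\dot\beta)\neq0$ at $x_l$. Choose small disjoint neighbourhoods $N_l\Subset M$ of the $x_l$, with $N_0\Subset D$ and
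\begin{equation}\label{eq_gap}
\inf_{N_l}t\ge\sup_{N_0}t+2\delta_0\qquad(l\ge1)
\end{equation}
for some $\delta_0>0$.

Let $\chi\ge0$ be supported near $p$, with $\chi(p)>0$; then $\alpha(x_0)>0$. Let $\mathcal B$ be the union of the future null geodesics leaving $\supp\chi$ in the direction $L$. Let $\Pi$ be elliptic at, and microsupported near, the point over $\Sigma$ on the bicharacteristic through $(x_0,\eta_0)$. Call a null geodesic a \emph{ray} if it is the projection of a bicharacteristic meeting the microsupport of $\Pi$, and let $\mathcal T$ be the union of the rays. The closed sets $\mathcal B$ and $\mathcal T$ shrink to the part of $\sigma$ after $p$ and to $\beta$ as the supports shrink. So we can arrange that:
\begin{itemize}
\item $\mathcal B\cap\mathcal T\cap K\subset N_0\cup\dots\cup N_d$;
\item in $N_l$, the geodesics forming $\mathcal B$ are tangent to $\nabla f_l$;
\item in $N_l$, the derivative of $f_l$ along every ray is nonzero.
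\end{itemize}
Fix a partition of unity $\vartheta_0,\dots,\vartheta_d,\vartheta',\vartheta''$ near $K$, subordinate to the cover $N_0,\dots,N_d$, $M\setminus\mathcal B$, $M\setminus\mathcal T$. Then $\vartheta_0=1$ near $x_0$.

\step{2. The incident and the scattered waves.}
Write $V=V_{q_2}$. By \eqref{eq_V} and (M3), for $\pm\omega>0$,
\begin{equation}\label{eq_wkb}
\widehat V=\alpha_l^\pm e^{\ii\omega f_l}+O(\langle\omega\rangle^{-1})\ \text{ on }\supp\vartheta_l,\qquad
\widehat V=O(\langle\omega\rangle^{-1})\ \text{ on }\supp\vartheta',
\end{equation}
with smooth $\alpha_l^\pm$ and $\alpha_0^\pm=\alpha$.

At the caustics we need only a weaker bound. For $\phi\in C_0^\infty(\R)$,
\[
\int\phi(\tau)\langle V_\tau,r\rangle\,d\tau=\int\chi\,\phi'(f)\,G_{q_2}^-r\,dV,
\]
where the advanced solution $G^-_{q_2}r$ is bounded in $H^1_{\rm loc}$ by $C\|r\|$. One integration by parts shows that $\langle V_\tau,r\rangle$ has norm at most $C\|r\|$ in $L^2_\tau$. Now let $\mathsf k(\tau,y,x)$ be smooth and compactly supported. Expanding it in a Fourier series in $(\tau,y)$, we find that
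\begin{equation}\label{eq_smooth}
r\longmapsto\langle V_\tau,\mathsf k(\tau,y,\cdot)\,r\rangle\quad\text{is bounded from }L^2(K)\text{ to }L^2_\tau H^2_y .
\end{equation}

On sources supported in $M$ we have $\Pi G_{q_1}=\Pi(G_{q_1}-G_{q_1}^-)$. By (M1) and (M2), $Z$ is a Fourier integral operator, and its kernel is smooth for source points outside $\mathcal T$. Let $\vartheta\in C_0^\infty(M)$, and let $\varphi$ have nonzero derivative along the rays on $\supp\vartheta$. Both $\{\varphi=\tau\}$ and $\Sigma$ are then transversal to the rays. So the operators
\begin{equation}\label{eq_trace}
h\longmapsto Z\bigl(\vartheta h\,\delta(\varphi-\tau)\bigr)
\end{equation}
form a smooth family of Fourier integral operators of order $\frac14-\frac32+\frac14=-1$, associated with the local canonical graphs obtained by following the rays. They are uniformly bounded from $L^2(\{\varphi=\tau\})$ to $H^1(\Sigma)$. The choice $\varphi=t$ gives $\|Zh\|_{H^1(\Sigma)}\le C\|h\|_{L^1_tL^2}$ for $h$ supported in $K$.

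All these bounds, and those below, are uniform over admissible potentials when $k$ is large. Indeed, phases and principal symbols do not involve $q_1,q_2$. Each bound uses the expansions to a fixed finite order, with finitely many derivatives of the amplitudes and remainders. The amplitudes solve transport equations containing finitely many derivatives of the potentials, and the remainders are controlled by energy estimates.

\step{3. Decomposition of $\cA$.}
Inserting the partition of unity and \eqref{eq_wkb}, we write
\[
\cA=S+\cA_1+\cA_2+\cA_3,\qquad(Sr)(\tau)=Z\bigl(\vartheta_0\alpha r\,\delta(f-\tau)\bigr).
\]
Here $\cA_1$ collects the leading terms in \eqref{eq_wkb} with $l\ge1$, $\cA_2$ collects all the $O(\langle\omega\rangle^{-1})$ terms, and $\cA_3r=\cA(\vartheta''r)$. By Plancherel's theorem and the bound for \eqref{eq_trace},
\[
\int_{\pm\omega>0}\|Z(\vartheta_l\alpha_l^\pm e^{\ii\omega f_l}r)\|^2_{H^1}\,d\omega\le2\pi\int\|Z(\vartheta_l\alpha_l^\pm r\,\delta(f_l-\tau))\|_{H^1}^2\,d\tau\le C\|r\|^2_{L^2(N_l)} .
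\]
In particular $S:L^2\to\cY$ is bounded. Using also $\langle\omega\rangle^{-1}\in L^2(\R)$ and \eqref{eq_smooth}, we get
\begin{equation}\label{eq_parts}
\begin{gathered}
\|\cA_1r\|_\cY\le C\|r\|_{L^2(N_1\cup\dots\cup N_d)},\qquad\|\cA_2r\|_\cY\le C\|r\|_{L^1_tL^2},\\
\|\cA_3r\|_{L^2(\R;H^2(\Sigma))}\le C\|r\| .
\end{gathered}
\end{equation}
This proves (a).

\step{4. Inversion of the main term.}
Use coordinates $(f,y)$ on $N_0$. The operator $S$ acts leaf by leaf. A ray meets $D$ in a connected arc, along which $f$ is nondecreasing, and strictly increasing in $N_0$. So it meets each leaf at most once in $N_0$. By (M2), $S^*S$ is a smooth family of pseudodifferential operators of order zero in $y$. It is elliptic at the restriction of $\eta_0$ to the leaf through $x_0$. This restriction equals that of $\xi_0$, and it is nonzero.

Choose $\mathcal W$ away from $\pm df$, and so small that $S^*S$ is elliptic at the restrictions of its covectors. By (M4),
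\[
B=B'S^*S+R,
\]
where $R:L^2\to H^1$ is bounded, and $B'$ has order zero and is microsupported away from $\pm df$. In particular $B'$ maps $L^2_fH^1_y$ to $H^1$. Also $S^*$ maps $L^2(\R;H^2(\Sigma))$ to $L^2_fH^1_y$, by (M2).

\step{5. Earlier times.}
Write $r=r_++r_-$ with $r_+=1_{\{t>T-\delta\}}r$. We claim that
\begin{equation}\label{eq_early}
\|\kappa S^*\cA r_-\|_{L^2_fH^1_y}\le C_{T,\delta,\kappa}\|r\| .
\end{equation}
The kernel of $S^*\cA$ is $\mathsf k(x,x')V_{f(x)}(x')$, where $\mathsf k$ is the kernel of the leafwise composition $S^*Z$. It is smooth unless $x\in\supp\vartheta_0$ and $x'$ lie on a common ray. Consider such a pair with $x\in\supp\kappa$ and $t(x')\le T-\delta$, so that $x'<x$.

Then $x'\notin J^+(\supp\chi\cap\mathcal H_{f(x)})$. Otherwise a causal curve would run from $\mathcal H_{f(x)}$ to $x'$, and then along the ray to $x$. It would lie in $D$, with $f$ nondecreasing along it and strictly increasing near $x$, which is absurd. So these pairs avoid a closed set, independent of the potentials, which contains the support of $V_{f(x)}(x')$. We may therefore replace $\kappa(x)\mathsf k(x,x')$ by a smooth kernel, and \eqref{eq_early} follows from \eqref{eq_smooth}.

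\step{6. Conclusion.}
We have $Sr_+=\cA r-\cA r_--(\cA_1+\cA_2+\cA_3)r_+$. Hence $\kappa Br=r'+r''$ with
\begin{align*}
r'&=B'\kappa S^*(\cA r-\cA_1r_+-\cA_2r_+),\\
r''&=\kappa Br_-+\kappa Rr_++[\kappa,B']S^*Sr_+-B'\kappa S^*(\cA r_-+\cA_3r_+).
\end{align*}
The bound on $r''$ follows from pseudolocality, \eqref{eq_parts}, and Steps~4 and~5. If $\kappa=0$ on $N_0$, then $r'=0$. Otherwise \eqref{eq_gap} gives $N_l\subset\{t>T+\delta\}$ for $l\ge1$. The bound on $r'$ then follows from \eqref{eq_parts}, since
\[
\|r_+\|_{L^1_tL^2}\le C\delta^{1/2}\|r\|_{L^2(t>T-\delta)}+C\|r\|_{L^2(t>T+\delta)} .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm_main}}

Cover the cosphere bundle over $K$ by finitely many sets $\mathcal W_i$ from Proposition~\ref{prop_micro}. Take the corresponding beams, filters and operators $\cA^i$, and take $k$ large enough for all of them and for Proposition~\ref{prop_wave}. Choose operators $B_i$ as in part (b), such that $\sum_iB_i$ is the identity on $L^2(K)$ up to a smoothing operator.

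\step{1. The first inequality.}
By \eqref{eq_w} and part (a), the first sum in \eqref{eq_E} is at most $C\|q_1-q_2\|^2$. The $H^n$ energy estimate and Sobolev embedding give $\|\widehat V_{q_2}(\omega)\|_{L^\infty(K)}\le C\langle\omega\rangle^n$. By \eqref{eq_w}, the energy norm of $\widehat w^i(\omega)$ on $\Sigma$ is then at most $C\langle\omega\rangle^n\|q_1-q_2\|$. This bounds the second sum.

\step{2. The weak limit.}
Suppose that the second inequality fails. Then there are admissible $q_{1,m}\neq q_{2,m}$ with $\mathcal E_m/\|q_{1,m}-q_{2,m}\|\to0$. Put
\[
r_m=\frac{q_{1,m}-q_{2,m}}{\|q_{1,m}-q_{2,m}\|}.
\]
After passing to a subsequence, $r_m\rightharpoonup r$ in $L^2(K)$ and $q_{1,m}\to q$ uniformly. By Proposition~\ref{prop_wave} we may also assume that, for each beam, the amplitudes $\tilde b_m$ in \eqref{eq_V} for $q_{2,m}$ converge in $C^1_{\rm loc}$ to some $\tilde b$ with $\tilde b^\sharp=\alpha$. We claim that $r=0$.

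If not, let $x_0$ maximize $t$ on $\supp r$, and put $T=t(x_0)$. One of our beams has $x_0\in D$ and $\alpha(x_0)>0$. For $\phi\in C_0^\infty(\R)$ let $u_m=G_{q_{2,m}}(\chi\phi(f))$. This is the pairing in $\tau$ of $V_{q_{2,m},\tau}$ with a test function whose derivative equals $\phi$ near $f(\supp\chi)$. By \eqref{eq_w} and the second sum in \eqref{eq_E}, the Cauchy data of $G_{q_{1,m}}(r_mu_m)$ on $\Sigma$ tend to zero.

The $u_m$ are bounded in $C^1$ near $K$, so a subsequence converges uniformly on $K$ to some $u$. By (L5), $G_q(ru)$ has zero Cauchy data on $\Sigma$, and hence vanishes for $t>T$. By \eqref{eq_V} and the causal convexity of $D$,
\[
G_q(ru)=\int\phi(\tau)W_\tau\,d\tau\qquad\text{in }D,
\]
where $W_\tau\in H^1_{\rm loc}(D)$ is the retarded solution of $(\Box_g+q)W_\tau=r\,\tilde b(\cdot,\tau)H(f-\tau)$. It depends continuously on $\tau$, and $\phi$ is arbitrary, so $W_\tau=0$ for $t>T$. It also vanishes for $f<\tau$, by finite speed of propagation. Proposition~\ref{prop_local_q} gives $r=0$ near $x_0$, a contradiction.

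\step{3. No loss of mass.}
Thus $r_m\to0$ in $H^{-1}$. Along a subsequence, $|r_m|^2dV$ converges weakly to a probability measure $\mu$ on $K$. Now let $T=\max_{\supp\mu}t$, and take $\delta,\kappa$ as in part (b). Then $\|r_m\|_{L^2(t>T+\delta)}\to0$, and $\|\cA^i_mr_m\|_\cY\to0$ by \eqref{eq_w}. In the identity
\[
\|\kappa r_m\|^2=\sum_i(\kappa B_ir_m,\kappa r_m)+o(1),
\]
the terms $r''$ contribute $o(1)$, since they are bounded in $H^1$. The bound on $r'$ therefore gives
\[
\int\kappa^2\,d\mu\le C\delta\,\mu(\{t\ge T-\delta\}),
\]
with $C$ independent of $\delta$ and $\kappa$. Choose $\delta$ with $C\delta<1$ and $\mu(\{t=T-\delta\})=0$, and let $\kappa$ increase to the indicator function of $\{t>T-\delta\}$. We get $\mu(\{t>T-\delta\})=0$, contrary to the definition of $T$.\qed

\subsection{Proof of Theorem~\ref{thm_potential}}

We state the gluing argument of \cite[Lemma~4.4]{FO} for two metrics.

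\begin{lemma}\label{lem_glue}
Let $P_j=\Box_{g_j}+q_j$, $j=1,2$, with $g_j$ globally hyperbolic, and let $G_j$ be the retarded solution operators. Suppose that the coefficients and time orientations agree outside $M$, and that $\mathcal C_{g_1,q_1}\subset\mathcal C_{g_2,q_2}$. Then $G_1F=G_2F$ in $\Omega$ for all $F\in C_0^\infty(\Omega)$.
\end{lemma}

\begin{proof}
Replace $G_1F$ in $\overline M$ by a solution of $P_2u=0$ with the same Cauchy data. The resulting function $\tilde u$ is $C^1$ and piecewise smooth, so $P_2\tilde u=F$. It is supported in the $g_1$-causal future of $Q=\overline M\cup\supp F$. This is also the $g_2$-causal future of $Q$, as one sees by starting each causal curve at its last point in $Q$. By (L5), $\tilde u=G_2F$.
\end{proof}

Under the hypotheses of Theorem~\ref{thm_potential}, the lemma gives $\widehat w^i(\omega)=0$ in $\Omega$ for all $i$ and $\omega$. So $\mathcal E=0$, and Theorem~\ref{thm_main} yields $q_1=q_2$.\qed

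\section{Recovery of the metric}\label{sec_metric}

We write $P_j=\Box_{g_j}+q_j$, and let $G_j$ and $J_j^\pm$ refer to $P_j$ and $g_j$. The function $t$ is a Cauchy temporal function for $g_1$. All functions are real. We prove a slightly stronger result.

\begin{theorem}\label{thm_source}
Let $g_j,q_j$ be as in Theorem~\ref{thm_metric}. Let $\cO$ be a connected open set with $\overline\cO\subset\Omega$, which contains a future-inextendible timelike curve and meets $J_j^-(x)$ for all $x\in\M$ and $j=1,2$. If $G_1F=G_2F$ in $\Omega$ for all $F\in C_0^\infty(\cO)$, then the conclusions of Theorem~\ref{thm_metric} hold.
\end{theorem}

\subsection{Preliminary lemmas}

Assume the hypotheses of Theorem~\ref{thm_source}. For $x\in\M$ define a distribution $e_j(x)$ on $\cO$ by $e_j(x)(F)=G_jF(x)$.

\begin{lemma}\label{lem_support}
For every $x\in\M$,
\begin{equation}\label{eq_support}
\emptyset\neq\partial J_j^-(x)\cap\cO\subset\supp e_j(x)\subset J_j^-(x).
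\end{equation}
If $x\notin\cO$, then $F\mapsto(G_jF(x),dG_jF(x))$ maps $C_0^\infty(\cO)$ onto $\R\times T^*_x\M$.
\end{lemma}

\begin{proof}
The last inclusion is finite speed of propagation. The connected set $\cO$ meets $J_j^-(x)$, and its timelike curve eventually leaves $J^-_j(x)$. So $\cO$ meets $\partial J_j^-(x)$. Let $p_0$ be any point of the intersection. Note that
\begin{equation}\label{eq_test}
e_j(x)(P_j\phi)=\phi(x),\qquad\phi\in C_0^\infty(\cO).
\end{equation}
This shows that $p_0\in\supp e_j(x)$ if $p_0=x$.

Otherwise, apply Lemma~\ref{lem_optical} to an achronal segment from $p_0$ to $x$, with $p$ close to $p_0$. Take $\chi\ge0$ supported near $p$ with $\chi(p)>0$, so that $\alpha(x)>0$ in Proposition~\ref{prop_wave}. Smooth averages in $\tau$ of $\chi H(f-\tau)$ are smooth sources supported in $\supp\chi$. The $1$-jets at $x$ produced by such sources form a linear space, which is closed. It therefore contains the jet of $U_\tau$ for each $\tau<f(x)$. As $\tau\uparrow f(x)$, these jets have nonzero value and converge to $(0,\alpha(x)df(x))$. Since $\supp\chi$ can be taken arbitrarily close to $p_0$, we get $p_0\in\supp e_j(x)$. By Lemma~\ref{lem_optical}(b), the covectors $df_{a'}(x)$ span $T_x^*\M$, and surjectivity follows.
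\end{proof}

In particular $e_j(x)\neq0$. We write $e\parallel e'$ if two distributions are proportional. The next lemma supplies waves that are first arrivals for both metrics at once.

\begin{lemma}\label{lem_common}
Let $i,j\in\{1,2\}$ and suppose that $e_i(x)\parallel e_j(y)$.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item If $x,y\notin\cO$, there are $p_0\in\cO$, a $g_i$-achronal segment from $p_0$ to $x$, and a $g_j$-achronal segment from $p_0$ to $y$, which coincide near $p_0$.
\item If $i=j$, then $x=y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) As above, $\cO$ contains a boundary point $p_0$ of the closed set $J_i^-(x)\cup J_j^-(y)$. It lies in neither $I_i^-(x)$ nor $I_j^-(y)$. By symmetry assume that $p_0\in\partial J_i^-(x)$, and let $\sigma$ be a $g_i$-achronal segment from $p_0$ to $x$. Take $p\neq p_0$ on it with $\sigma[p_0,p]\subset\cO$. Then $p\in\partial J_i^-(x)$, so by \eqref{eq_support}
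\[
p\in\supp e_i(x)=\supp e_j(y)\subset J_j^-(y).
\]
Follow $\sigma[p_0,p]$ by a $g_j$-causal curve from $p$ to $y$. The result is $g_j$-causal, since the metrics agree on $\cO$. As $p_0\notin I_j^-(y)$, it is a $g_j$-achronal segment, by (L3).

(b) If $x$ or $y$ lies in $\cO$, use \eqref{eq_test}. Otherwise (a) shows that they lie on one null geodesic $\sigma$. Suppose that $x<y$. By \eqref{eq_support}, each $z\in\partial J_j^-(y)\cap\cO$ satisfies $z\le x<y$ and $z\not\ll y$. By (L3), $z$ lies on the maximal extension of $\sigma$. But $\partial J_j^-(y)\cap\cO$ is a nonempty topological manifold of dimension $n\ge2$, a contradiction. The case $y<x$ is symmetric.
\end{proof}

\subsection{Proof of Theorem~\ref{thm_source}}

\mbox{}
\step{1. The candidate map.}
Define $\Phi(x)=y$ whenever $e_1(x)\parallel e_2(y)$, and define $\rho(x)\neq0$ by $e_1(x)=\rho(x)e_2(y)$. By Lemma~\ref{lem_common}(b), $\Phi$ is a well-defined injective map on a subset of $\M$. Its graph is closed, and on its domain
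\begin{equation}\label{eq_match}
G_1F=\rho\,\Phi^*(G_2F),\qquad F\in C_0^\infty(\cO).
\end{equation}
On $\Omega$ we have $\Phi=\mathrm{id}$ and $\rho=1$. So $\Phi$ maps points of $\overline M$ into $\overline M$.

Let $\mathcal U$ be the open set of points near which $\Phi$ is defined, is a local diffeomorphism, and satisfies
\begin{equation}\label{eq_intertwine}
P_1(\rho\,\Phi^*u)=\lambda\,\Phi^*(P_2u)\qquad\text{for all }u\in C^\infty(\M),
\end{equation}
for some smooth nonvanishing $\lambda$. (Here $\rho$ is smooth by \eqref{eq_match}.) Then $\Omega\subset\mathcal U$. Suppose that $\mathcal U\neq\M$. Let $x_0\in\overline M$ maximize $t$ on the compact set $\M\setminus\mathcal U$, and put $T=t(x_0)$.

As $x\to x_0$ within $\{t>T\}$, the points $\Phi(x)$ stay in a compact set. Every accumulation point $y_0$ satisfies $e_1(x_0)\parallel e_2(y_0)$, so there is only one. Thus $\Phi(x)\to y_0=\Phi(x_0)\in\overline M$.

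\step{2. Wave coordinates.}
By Lemma~\ref{lem_support} there are $F_*,F_0,\dots,F_n\in C_0^\infty(\cO)$ such that $G_1F_*(x_0)\neq0$, the $1$-jets of the $n+2$ functions $G_1F_\bullet$ at $x_0$ are independent, and so are those of the $G_2F_\bullet$ at $y_0$. Indeed, each of the three conditions is the nonvanishing of a nonzero polynomial in the sources. Also $G_2F_*(y_0)\neq0$, by \eqref{eq_match}. Put
\[
\varrho_j=G_jF_*,\qquad\kappa_j=\varrho_j^{-1}(G_jF_0,\dots,G_jF_n).
\]
Then $\kappa_1$ and $\kappa_2$ are charts near $x_0$ and $y_0$, with $\kappa_1(x_0)=\kappa_2(y_0)$. We take their domains disjoint from $\overline\cO$. By \eqref{eq_match} and Step~1, near $x_0$ and for $t>T$ we have
\begin{equation}\label{eq_Phi}
\Phi=\kappa_2^{-1}\circ\kappa_1,\qquad\rho=\varrho_1/\Phi^*\varrho_2 .
\end{equation}

Identify the two neighbourhoods by means of these charts. The operator $u\mapsto\varrho_j^{-1}P_j(\varrho_ju)$ annihilates the constants and the coordinate functions, so it equals $-g_j^{ab}\partial_a\partial_b$. By \eqref{eq_intertwine}, $g_1$ and $g_2$ are proportional for $t\ge T$. The factor is positive, because both have the same signature and $n\ge2$. Hence we can multiply the $g_j$ by positive functions near $x_0$ to obtain metrics $\tilde g_j$ with
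\[
\tilde g_j^{-1}(dt,dt)=-1,\qquad\tilde g_1=\tilde g_2\ \text{ for }t>T .
\]
Let $\tilde P_j=-\tilde g_j^{ab}\partial_a\partial_b$.

\step{3. First arrivals.}
Apply Lemma~\ref{lem_common}(a) to $x_0$ and $y_0$, and choose $a<p$ on the common initial part of the two segments, inside $\cO$. Lemma~\ref{lem_optical}, with the same curves $\gamma_{a'}$ for both metrics, gives diamonds $D_1\ni x_0$ and $D_2\ni y_0$ and optical functions $f_{j,a'}$ on $D_j$. Near $p$ their construction involves only the metric near $\sigma[a,p]\subset\cO$. So $f_{1,a'}=f_{2,a'}$ on a fixed neighbourhood of $p$ in $D_1\cap D_2\cap\cO$, for all $a'$ close to $a$.

Take $\chi\ge0$ supported in this neighbourhood, with $\chi(p)>0$. The source $\chi H(f_{j,a'}-\tau)$ does not depend on $j$. Put
\[
u_{j,a'}(\cdot,\tau)=\varrho_j^{-1}\,G_j\bigl(\chi H(f_{j,a'}-\tau)\bigr).
\]
These functions solve $\tilde P_ju=0$ in the chart, and they have the form \eqref{eq_U}. Their leading amplitudes are nonzero at $x_0$ and $y_0$ for $a'=a$, hence for $a'$ close to $a$. Applying \eqref{eq_match} to averages in $\tau$, we see that $u_{1,a'}=u_{2,a'}$ for $t>T$.

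By Lemma~\ref{lem_optical}(b), the directions of $df_{1,a'}(x_0)$ fill an open set of null directions. A quadratic form vanishing on such a set vanishes on the whole null cone, by analyticity and $n\ge2$. It is then a multiple of $\tilde g_1^{-1}(x_0)$. By finite dimensionality, finitely many $a'$ already force this conclusion. Proposition~\ref{prop_local_g} now gives $\tilde P_1=\tilde P_2$ near $x_0$.

\step{4. Conclusion.}
Fix a small lens $X$ at $x_0$. For any $F\in C_0^\infty(\cO)$, the functions $\varrho_j^{-1}G_jF$, $j=1,2$, solve the same homogeneous wave equation near $X$ and agree for $t>T$. Hence they agree on $X$. So $\Phi$ is defined, and given by \eqref{eq_Phi}, on a full neighbourhood of $x_0$. There \eqref{eq_intertwine} follows from $\tilde P_1=\tilde P_2$. Thus $x_0\in\mathcal U$, a contradiction.

We have shown that $\Phi:\M\to\M$ is an injective local diffeomorphism. The hypotheses are symmetric in the two operators, so it is also onto. By connectedness $\rho>0$. The principal symbols in \eqref{eq_intertwine} give $\Phi^*g_2=cg_1$ with $c=\lambda/\rho>0$. Dividing \eqref{eq_intertwine} by $\rho$ and cancelling $\Box_{g_1}$, we obtain
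\[
-2g_1(\nabla\log\rho,\nabla u)+\rho^{-1}(P_1\rho)\,u=-\tfrac{n-1}2\,g_1(\nabla\log c,\nabla u)+c\,(\Phi^*q_2)\,u
\]
for all $u$. Since $c=\rho=1$ on $\Omega$, this gives $c=\rho^{4/(n-1)}$ and \eqref{eq_gauge}. If $q_1=q_2=0$, then $\rho-1$ is a compactly supported solution of $\Box_{g_1}u=0$, so $\rho=1$.\qed

\subsection{Proof of Theorem~\ref{thm_metric}}

Let $\gamma$ be the given curve, and let $t_-<\min_{\overline M}t$. The set $\gamma\cup\{t\le t_-\}$ is closed, connected and disjoint from $\overline M$. Let $\cO$ be a connected open neighbourhood of it with $\overline\cO\subset\Omega$. A past-inextendible $g_j$-timelike curve eventually stays outside $\overline M$. From then on it is $g_1$-timelike, so it enters $\{t<t_-\}$. Hence $\cO$ meets every $J_j^-(x)$. Lemma~\ref{lem_glue} and Theorem~\ref{thm_source} complete the proof.\qed

\begin{remark}[Lateral data]
Let $g_1,g_2$ be globally hyperbolic metrics on $\R^{1+n}$, equal to the Minkowski metric outside a compact subset of $(-T,T)\times B$, where $B$ is a ball. Suppose that the solutions of $\Box_{g_j}u=0$ in $\R\times B$ vanishing in the far past have the same Cauchy data on $\R\times\partial B$. Then $g_1$ and $g_2$ are isometric. Indeed, gluing shows that $(G_1-G_2)F$ is supported in $[-T,\infty)\times\overline B$ whenever $F$ is supported outside the closed cylinder. For $t>T$ its spatial Radon transform solves the one-dimensional wave equation and stays supported in a bounded interval, so it vanishes. Theorem~\ref{thm_source} then applies, with $M$ a large ball in $\R^{1+n}$ and $\cO=\R\times\{|x|>R\}$ for large $R$.
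\end{remark}

\appendix

\section{Facts from Lorentzian geometry}

Let $(\M,g)$ be connected and globally hyperbolic. We write $p\le x$ for $x\in J^+(p)$, $p<x$ if also $p\neq x$, and $p\ll x$ for $x\in I^+(p)$.

\begin{enumerate}[label=(L\arabic*),leftmargin=*]
\item There is a Cauchy temporal function $t$. Its gradient is past-directed and timelike, and it maps each inextendible causal curve onto $\R$. It gives a splitting $\M\cong\R\times\Sigma$ in which the lines $\R\times\{y\}$ are timelike \cite{BS}.
\item The relation $\le$ is closed, and $\partial J^-(x)=J^-(x)\setminus I^-(x)$ is a topological hypersurface. Diamonds are causally convex and globally hyperbolic \cite[Chapter~14]{ON}.
\item If $p\not\ll x$, every causal curve from $p$ to $x$ is, up to parametrization, an unbroken null geodesic. None of its interior points is conjugate to an endpoint \cite[Chapter~10]{ON}.
\item Along a null geodesic, the points conjugate to a given point are isolated \cite[Chapter~10]{BEE}.
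\item For compactly supported $F$, the equation $(\Box_g+q)u=F$ has a unique solution $G_qF$ supported in the causal future of a compact set, and $\supp G_qF\subset J^+(\supp F)$. The same holds if $F$ is only supported in the causal future of a compact set. The Cauchy problem is well posed, with finite speed of propagation and the usual energy estimates \cite[Chapter~3]{BGP}, \cite[Chapter~23]{Ho}. By Gronwall's inequality, the $H^1$ theory extends to bounded $q$, and the solution operator depends continuously in norm on $q\in L^\infty$. We write $G_q^-$ for the advanced operator.
\end{enumerate}

\section{Facts from microlocal analysis}

\begin{enumerate}[label=(M\arabic*),leftmargin=*]
\item The operator $G_q-G_q^-$ is a Fourier integral operator of order $-\frac32$. Its canonical relation consists of the pairs of points on a common null bicharacteristic. Its principal symbol vanishes nowhere and does not depend on $q$ \cite[Theorem~6.5.3 and Section~6.6]{DH}.
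\item Away from the conormal directions, restriction to a hypersurface and its transpose are Fourier integral operators of order $\frac14$. Under transversal composition, orders add and principal symbols multiply. A compactly supported operator $S$ of order $m$ associated with a local canonical graph maps $H^s$ to $H^{s-m}$. If the relation is the graph of an injective map, then $S^*S$ is pseudodifferential, and elliptic where $S$ is \cite[Sections~25.2--25.3]{Ho}.
\item Let $\Lambda$ be the Lagrangian manifold swept out by the bicharacteristics through the graph of $df$. The geometrical optics solution $e^{\ii\omega f}(\alpha+O(\omega^{-1}))$ continues through caustics as an asymptotic solution given by oscillatory integrals associated with $\Lambda$, with amplitudes transported along the bicharacteristics. It decays rapidly away from the geodesics carrying the amplitudes. Where the part of $\Lambda$ carrying them is the graph of $df_l$, it has the form $e^{\ii\omega f_l}(\alpha_l^\pm+O(\omega^{-1}))$ as $\omega\to\pm\infty$ \cite[Section~1]{Du}. By (L5), it agrees with the exact solution up to a rapidly decaying error on compact sets.
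\item In coordinates $(s,y)$, let $b(s,y,D_y)$ be a smooth family of pseudodifferential operators in $y$. Let $B'$ be a pseudodifferential operator in $(s,y)$ whose symbol vanishes at high frequency in a conic neighbourhood of $\pm ds$. Then $B'b$ is a pseudodifferential operator in $(s,y)$, with the usual symbol expansion \cite[Theorem~18.1.35]{Ho}.
\end{enumerate}

\begin{thebibliography}{CJLT26}

\bibitem[AFO22]{AFO1} S. Alexakis, A. Feizmohammadi and L. Oksanen, \emph{Lorentzian Calder\'on problem under curvature bounds}, Invent. Math. 229 (2022).

\bibitem[AFO25]{AFO2} S. Alexakis, A. Feizmohammadi and L. Oksanen, \emph{Lorentzian Calder\'on problem near the Minkowski geometry}, J. Eur. Math. Soc. 27 (2025).

\bibitem[BZ14]{BZ} G. Bao and H. Zhang, \emph{Sensitivity analysis of an inverse problem for the wave equation with caustics}, J. Amer. Math. Soc. 27 (2014).

\bibitem[BGP07]{BGP} C. B\"ar, N. Ginoux and F. Pf\"affle, \emph{Wave equations on Lorentzian manifolds and quantization}, EMS, 2007.

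\bibitem[BLR92]{BLR} C. Bardos, G. Lebeau and J. Rauch, \emph{Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary}, SIAM J. Control Optim. 30 (1992).

\bibitem[BEE96]{BEE} J. Beem, P. Ehrlich and K. Easley, \emph{Global Lorentzian geometry}, 2nd ed., Marcel Dekker, 1996.

\bibitem[Bel87]{Be} M. Belishev, \emph{An approach to multidimensional inverse problems for the wave equation}, Dokl. Akad. Nauk SSSR 297 (1987).

\bibitem[BS05]{BS} A. Bernal and M. S\'anchez, \emph{Smoothness of time functions and the metric splitting of globally hyperbolic spacetimes}, Comm. Math. Phys. 257 (2005).

\bibitem[BK81]{BK} A. Bukhgeim and M. Klibanov, \emph{Global uniqueness of a class of multidimensional inverse problems}, Soviet Math. Dokl. 24 (1981).

\bibitem[CJLT26]{CJLT} L. Chen, Y. Jiang, H. Liu and L. Tao, \emph{Global recovery of Lorentzian principal geometry from the hyperbolic Dirichlet-to-Neumann map}, arXiv:2608.29332.

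\bibitem[Dui74]{Du} J. J. Duistermaat, \emph{Oscillatory integrals, Lagrange immersions and unfolding of singularities}, Comm. Pure Appl. Math. 27 (1974).

\bibitem[DH72]{DH} J. J. Duistermaat and L. H\"ormander, \emph{Fourier integral operators II}, Acta Math. 128 (1972).

\bibitem[Esk07]{Es} G. Eskin, \emph{Inverse hyperbolic problems with time-dependent coefficients}, Comm. Partial Differential Equations 32 (2007).

\bibitem[FO26]{FO} S. Filippas and L. Oksanen, \emph{Stability for a formally determined Lorentzian inverse problem}, arXiv:2610.10413.

\bibitem[H\"or85]{Ho} L. H\"ormander, \emph{The analysis of linear partial differential operators III, IV}, Springer, 1985.

\bibitem[KRS21]{KRS} V. Krishnan, Rakesh and S. Senapati, \emph{Stability for a formally determined inverse problem for a hyperbolic PDE with space and time dependent coefficients}, SIAM J. Math. Anal. 53 (2021).

\bibitem[KLU18]{KLU} Y. Kurylev, M. Lassas and G. Uhlmann, \emph{Inverse problems for Lorentzian manifolds and non-linear hyperbolic equations}, Invent. Math. 212 (2018).

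\bibitem[LLS20]{LLS} M. Lassas, T. Liimatainen and M. Salo, \emph{The Poisson embedding approach to the Calder\'on problem}, Math. Ann. 377 (2020).

\bibitem[LTU03]{LTU} M. Lassas, M. Taylor and G. Uhlmann, \emph{The Dirichlet-to-Neumann map for complete Riemannian manifolds with boundary}, Comm. Anal. Geom. 11 (2003).

\bibitem[ORS24]{ORS1} L. Oksanen, Rakesh and M. Salo, \emph{Rigidity in the Lorentzian Calder\'on problem with formally determined data}, preprint, 2024.

\bibitem[ORS26]{ORS2} L. Oksanen, Rakesh and M. Salo, \emph{Semiglobal uniqueness for the Lorentzian Calder\'on problem}, arXiv:2608.13116.

\bibitem[OS26]{OS} L. Oksanen and M. Sarkkinen, \emph{Counterexamples to the Lorentzian Calder\'on problem}, arXiv:2604.20320.

\bibitem[O'N83]{ON} B. O'Neill, \emph{Semi-Riemannian geometry}, Academic Press, 1983.

\bibitem[RS20]{RS} Rakesh and M. Salo, \emph{The fixed angle scattering problem and wave equation inverse problems with two measurements}, Inverse Problems 36 (2020).

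\bibitem[Ste89]{St} P. Stefanov, \emph{Uniqueness of the multi-dimensional inverse scattering problem for time dependent potentials}, Math. Z. 201 (1989).

\bibitem[SY18]{SY} P. Stefanov and Y. Yang, \emph{The inverse problem for the Dirichlet-to-Neumann map on Lorentzian manifolds}, Anal. PDE 11 (2018).

\end{thebibliography}
\end{document}
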